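# The half-integer steps of the solvable filtration of knot concordance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\{\mathcal F_h\}$ be the Cochran–Orr–Teichner filtration of the knot concordance group. We prove that $\mathcal F_{n.5}/\mathcal F_{n+1}$ has infinite rank for every $n\ge1$, which settles a conjecture of Cochran and Teichner. We also prove that $\mathcal F_{0.5}=\mathcal F_1$. The examples come from the Conant–Teichner correspondence between claspers and grope cobordisms. They are detected by triple cup products with coefficients in injective modules.

## 1. Introduction

Let $M_K$ be the zero surgery on a knot $K\subset S^3$, and let $G^{(m)}$ denote the derived series of a group $G$. An *$m$-solution* for $K$ is a compact oriented 4-manifold $W$ with $\partial W=M_K$ such that:

- $H_1(M_K)\to H_1(W)$ is an isomorphism;
- $H_2(W)$ has a basis of embedded connected surfaces $L_i,D_i$ with trivial normal bundles, disjoint except that $L_i$ meets $D_i$ transversely once;
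- the fundamental groups of these surfaces map into $\pi_1(W)^{(m)}$.

It is an *$m.5$-solution* if, in addition, each $\pi_1(L_i)$ maps into $\pi_1(W)^{(m+1)}$. Knots with an $h$-solution form a subgroup $\mathcal F_h$ of the concordance group, and $\mathcal F_{0.5}$ consists of the algebraically slice knots [COT].

Let $\mathcal G_h$ and $\mathcal W_h$ consist of the knots bounding a symmetric grope, respectively a Whitney tower, of height $h\in\frac12\mathbb N$ in $D^4$. Then $\mathcal G_{h+2}\subset\mathcal W_{h+2}\subset\mathcal F_h$ by [Sc, Cor. 2] and [COT, Thms. 8.11, 8.12].

### Previous results

The quotients $\mathcal F_n/\mathcal F_{n.5}$ are nontrivial [COT, CocT] and have infinite rank [CHL1]. Cochran and Teichner conjectured that the other quotients $\mathcal F_{n.5}/\mathcal F_{n+1}$ are nontrivial for $n>0$ [CocT, §1]. To my knowledge, none of these quotients was known to be zero or nonzero, for any $n\geq 0$. The best partial results were the following.

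- Otto proved nontriviality of the analogous quotients for links with sufficiently many components [Ot].
- Davis, Martin, Otto and Park proved that algebraically slice knots of genus one are 1-solvable. They also treated higher genus under extra hypotheses [DMOP].
- Park and Powell found algebraically slice knots having no 1-solution with $\pi_1M_K\to\pi_1W$ onto. They proposed these as candidates for nonzero elements of $\mathcal F_{0.5}/\mathcal F_1$ [PP].

### New results

**Theorem A.** *For every $n\ge1$ there are infinitely many knots in $\mathcal G_{n+2.5}$ that are linearly independent modulo $\mathcal F_{n+1}$. Hence each of*
$$\mathcal F_{n.5}/\mathcal F_{n+1},\qquad \mathcal G_{n+2.5}/\mathcal G_{n+3},\qquad \mathcal W_{n+2.5}/\mathcal W_{n+3}$$
*has infinite rank.*

**Theorem B.** *Every algebraically slice knot is 1-solvable. That is, $\mathcal F_{0.5}=\mathcal F_1$.*

Our constructions are smooth and our obstruction applies to topological solutions, so both theorems hold in both categories. We do not decide whether $\mathcal G_{2.5}=\mathcal G_3$ or $\mathcal W_{2.5}=\mathcal W_3$.

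### Method

Conant and Teichner showed that surgery on a rooted tree clasper is the same as a grope cobordism [ConT]. We apply this to one clasper in two ways. Read from its root, the clasper gives a grope of height $n+2.5$. Read from its middle edge, it becomes a Y-clasper with a commutator as one leaf, so it changes the fundamental class of $M_K$ by a 3-torus. Sections 4–6 show that this 3-torus obstructs every $(n+1)$-solution when $n\ge1$. Section 7 shows that for $n=0$ such classes can always be killed.

Several ideas come from earlier work:

- the use of $[M_K]$ in the homology of a metabelian group (see [PP], who credit Cochran, Harvey, Orr and Teichner);
- infection of fibered ribbon knots [CocT];
- separation of summands by coprime polynomials [CHL2];
- lifting through nilpotent quotients in the manner of Stallings and Dwyer [Dw].

## 2. Preliminaries

Modules are left modules, and $[a,b]=aba^{-1}b^{-1}$. Put $\Lambda=\mathbb Z[t^{\pm1}]$.

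Let $\Gamma$ be poly-(torsion-free abelian), or PTFA. Then $\mathbb Q\Gamma$ is an Ore domain, with skew field of fractions $\mathcal K$. For any nontrivial homomorphism $\pi_1M_K\to\Gamma$ we have $H_*(M_K;\mathcal K)=0$ [COT, Prop. 2.11]. The Blanchfield form on $H_1(M_K;\mathbb Q\Gamma)$ is
$$\mathrm{Bl}(x,y)=c\cdot y\in\mathcal K/\mathbb Q\Gamma,$$
where $c$ is a $\mathcal K$-chain with boundary $x$. It satisfies $\mathrm{Bl}(rx,r'y)=r\,\mathrm{Bl}(x,y)\,\overline{r'}$.

The next lemma is known [COT, CHL1]. We include its short proof.

**Lemma 1.** *Let $W$ be an $m$-solution. Let $\pi_1W\to\Gamma$ be nontrivial on $\pi_1M_K$, where $\Gamma$ is PTFA and $\Gamma^{(m)}=1$. Then $\mathrm{Bl}$ vanishes on the kernel of $H_1(M_K;\mathbb Q\Gamma)\to H_1(W;\mathbb Q\Gamma)$.*

*Proof.* The surfaces $L_i,D_i$ lift to a basis of $H_2(W;\mathcal K)$ [COT, Prop. 4.3]. Suppose $x,y$ bound $\mathbb Q\Gamma$-chains $X,Y$ in $W$. Add a $\mathbb Q\Gamma$-combination of the lifts to $X$ to make it orthogonal to all of them. With $c$ as above, the cycle $X-c$ is then zero in $H_2(W;\mathcal K)$. Intersecting with $Y$ gives $c\cdot y=\pm X\cdot Y\in\mathbb Q\Gamma$. ∎

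Let $H$ be a disjoint union of handlebodies in a connected oriented 3-manifold $M$. Let $H'$ be a union of homology handlebodies with the same boundary, such that $H_1(\partial H)\to H_1(H)$ and $H_1(\partial H)\to H_1(H')$ have the same kernel. Replacing $H$ by $H'$ gives a manifold $M'$. Both $M$ and $M'$ lie in the space $X=M\cup_{\partial H}H'$.

**Lemma 2.** *Suppose the fundamental group of each component of $H$ maps into $\pi_1(M)^{(j)}$.*

*(a) The fundamental group of each component of $H'$ maps into $\pi_1(M')^{(j)}$.*

*(b) If $\Gamma^{(j)}=1$, any homomorphism $\pi_1M'\to\Gamma$ extends over $X$, trivially on $H\cup H'$. The inclusions induce isomorphisms*
$$H_1(M;\mathbb Q\Gamma)\cong H_1(X;\mathbb Q\Gamma)\cong H_1(M';\mathbb Q\Gamma).$$
*Their composite preserves Blanchfield forms when these are defined.*

*Proof.* (a) Put $G=\pi_1M'$, and suppose the groups of the components of $H'$ map into $G^{(i)}$ with $i<j$. The meridians of $H$ are null-homologous in $H'$, so they lie in $G^{(i+1)}$. Thus $\pi_1(M\setminus \operatorname{int}H)\to G/G^{(i+1)}$ factors through $\pi_1M$, and therefore kills the loops in $\partial H$. These loops generate $H_1(H')$. So the groups of the components of $H'$ map into $G^{(i+1)}$, and (a) follows by induction.

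(b) The extension exists by (a). By Mayer–Vietoris, each of the three modules is $H_1(M\setminus \operatorname{int}H;\mathbb Q\Gamma)$ modulo the lifts of the meridians. Represent $x,y$ outside $H$, and take a chain bounding $x$ that meets $H$ in meridian discs. Replace these discs by surfaces in $H'$. The surfaces lift, and the intersection with $y$ is unchanged. ∎

We use two facts about claspers.

**(Grope)** [ConT, §3.2]. Let $C$ be a tree clasper in a knot complement. Suppose one leaf, the root, bounds a disc that misses the rest of $C$ and meets the knot once. Then the knot and its surgery along $C$ cobound an embedded grope. The grope has one genus-one stage for each node of $C$, arranged according to the rooted tree. It lies near the knot, the clasper and the disc. Its tips are joined by disjoint annuli to parallel copies of the other leaves.

**(Y)** [Ma, Hab]. Surgery on a Y-clasper replaces its regular neighborhood $H$ by a handlebody $H'$ as above. The manifold $H'\cup-H$ is zero surgery on the Borromean rings, which is the 3-torus. The three leaves form a basis of its first homology.

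## 3. The knots

In Sections 3–6, fix $n\ge1$ and put $k=2^{n-1}$.

### 3.1 A fibered ribbon knot

Let
$$p(t)=t^4-3t^2+1-a\,t(t-1)^2.$$
Choose the integer $a>0$ so large that $|p(\zeta)|>1$ for every root of unity $\zeta\neq1$ of order at most $\max(k,6)$.

We have $p(1)=-1$ and $p(-1)>0$. So $p$ has two nonreal roots on the unit circle, a real root greater than 1, and the inverse of that real root. A nonconstant monic integral factor omitting the largest root must be the quadratic with the two unimodular roots. That quadratic would be cyclotomic, which the choice of $a$ excludes. Hence $p$ is irreducible.

Let $F=\mathbb Q(\lambda)$, where $p(\lambda)=0$. Then $\lambda$ is an algebraic unit and is not a root of unity. The norm of $\lambda^j-1$ is $\pm\prod_{\zeta^j=1}p(\zeta)$, so $\lambda^j-1$ is not a unit for $2\le j\le k$. Writing $q=1+(t-1)q_1$, we deduce:
$$q(\lambda^j)\ne0\quad\text{whenever } q\in\Lambda,\ q(1)=1,\ 2\le j\le k.\tag{1}$$

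Every monic Alexander polynomial is realized by a fibered knot [Bu]. Let $R_0$ be a fibered knot with polynomial $p$, and put
$$R=3R_0\,\#\,(-3R_0).$$
This knot is fibered and ribbon. Choose an element of the commutator subgroup of the group of $R_0$ that is nonzero in the rational Alexander module. Let $a_1,a_2,a_3$ be its copies in the three summands $R_0$.

With indices modulo 3, define
$$a_{i,0}=a_i,\qquad a_{i,r+1}=[a_{i+1,r},a_{i+2,r}].$$
Set
$$\gamma_1=a_{1,n-1},\qquad \gamma_2=a_{2,n-1},\qquad \gamma_3=\gamma_1\gamma_2.$$
These elements lie in $\pi_1(S^3\setminus R)^{(n)}$. Represent them by curves, with basing paths, that form an unlink in $S^3$. This is possible because crossing changes among the curves preserve their homotopy classes.

### 3.2 Infection

For a prime $\ell$, put $\alpha_\ell=(\ell+1)/\ell$. Let $J_\ell$ be a ribbon knot whose Alexander polynomial is the quadratic with roots $\alpha_\ell^{\pm1}$. For example, take the pretzel knot $P(2\ell+1,-2\ell-1,2\ell+1)$.

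Infect $R$ by $J_\ell$ along each $\gamma_i$. That is, replace a neighborhood of $\gamma_i$ by a copy $E_i$ of the exterior of $J_\ell$, interchanging meridians and longitudes. The resulting knot $K^0_\ell\subset S^3$ is slice.

Choose $\eta_i\in\pi_1(E_i)^{(1)}$ generating the rational Alexander module of $J_\ell$, and base it along the path chosen for $\gamma_i$. By Lemma 2(a),
$$\eta_i\in\pi_1(S^3\setminus K^0_\ell)^{(n+1)}.$$
Let $\mu$ be a based meridian of $K_\ell^0$.

### 3.3 One clasper read in two ways

**Proposition 3.** *There is a knot $K_\ell\in\mathcal G_{n+2.5}$ obtained from $K_\ell^0$ by surgery on a Y-clasper whose leaves, based through its node, represent*
$$\eta_1,\qquad\eta_2,\qquad[\mu,\eta_3]^{\pm1}.$$

*Proof.* Each $\eta_i$ bounds a map of a grope of height $n+1$ into $S^3\setminus K^0_\ell$. A standard three-dimensional neighborhood of a grope is a handlebody. By embedding the spines of these handlebodies and thickening, we obtain disjoint embedded gropes $G_i$ whose boundaries represent the $\eta_i$. Frame $\partial G_i$ by the bottom stage. The clasper edges below can be routed in any homotopy class while avoiding these gropes.

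Let $h\cup h'$ be a small zero-framed Hopf link. Take two Y-claspers:

- $Y_1$ has as leaves $h$, a small meridian of $K^0_\ell$, and $\partial G_3$. Its edges are chosen so that the last two represent $\mu$ and $\eta_3$.
- $Y_2$ has leaves $h'$, $\partial G_1$ and $\partial G_2$.

Let $K_\ell$ be the result of surgery on both.

*First reading.* Cancel the Hopf pair [ConT, §3.1]. This gives a single tree clasper with two nodes, rooted at the meridian. Apply (Grope), and attach the $G_i$ to the three tips.

We obtain an embedded grope cobordism from $K^0_\ell$ to $K_\ell$. One basis curve of its bottom stage bounds $G_3$, of height $n+1$. The other bounds a genus-one surface carrying $G_1$ and $G_2$, which is a grope of height $n+2$. So the cobordism has height $n+2.5$. It is framed because it lies in $S^3$. Push it into $S^3\times I$ and add a slice disc for $K^0_\ell$. This shows that $K_\ell\in\mathcal G_{n+2.5}$.

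*Second reading.* Do the surgery on $Y_1$ first, with $h$ as root and $h'$ in the role of the knot. This surgery is supported in a neighborhood of $Y_1$ and the disc bounded by $h$. That neighborhood is a genus-two handlebody disjoint from $K^0_\ell$, and its fundamental group is free on the other two leaves.

In the standard genus-one model of [ConT, §3.2], the surgery changes $h'$ by the boundary of a punctured torus that is a spine of this handlebody. So $h'$ becomes freely homotopic to $[\mu,\eta_3]^{\pm1}$. A suitable choice of the edges of $Y_2$ gives the stated based classes. ∎

### 3.4 Setup for Theorem A

We will show that the $K_\ell$ are linearly independent modulo $\mathcal F_{n+1}$. Suppose instead that a nontrivial combination $K=\#_\ell\, n_\ell K_\ell$ has an $(n+1)$-solution $W$. After replacing $K$ by $-K$ if necessary, some $n_{\ell_0}$ is positive. Fix one copy of $K_{\ell_0}$ and call it *distinguished*.

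Write $M=M_K$. Let $M_0$ and $M_1$ be the zero surgeries on the corresponding sums of copies of $\pm K^0_\ell$ and of $\pm R$, respectively. Then:

- $M_1$ fibers over the circle.
- $M_0$ is obtained from $M_1$ by infections along curves $\gamma_j$, with exteriors $E_j$.
- $M$ is obtained from $M_0$ by Y-surgeries, one in each summand.

Number the infections so that $j=1,2,3$ belong to the distinguished copy. Let $d:M_0\to M_1$ be the usual degree-one map, which collapses each $E_j$ to a solid torus.

By Lemma 2 with $\Gamma=\mathbb Z$, the three manifolds have the same rational Alexander module and Blanchfield form.

## 4. A polycyclic representation of $\pi_1W$

Put $\pi=\pi_1W$. Since $H_1(W)=\mathbb Z$, multiplication by $t-1$ is onto on $H_1(W;\Lambda)$. So this finitely generated module is killed by some $q\in\Lambda$ with $q(1)=1$.

Let $V$ be the $p$-primary summand of $H_1(W;\mathbb Q[t^{\pm1}])$. It is a module over $\mathbb Q[t]/(p^r)$ for some $r$. By Hensel's lemma, this ring contains a root $\lambda$ of $p$ congruent to $t$ modulo $p$. Thus $V$ is a finite-dimensional $F$-vector space on which $t-\lambda$ is nilpotent. On the image of the Alexander module of $M$, which is killed by $p$, the element $t$ acts as $\lambda$.

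**Lemma 4.** *The $3n_{\ell_0}$ elements $a_i$ belonging to the copies of $K_{\ell_0}$ have $F$-linearly independent images in $V$.*

*Proof.* These elements are mutually orthogonal and have the same nonzero Blanchfield self-pairing. If $\sum c_ia_i$ maps to zero, Lemma 1 gives $\sum c_i\bar c_i=0$ in $F$, where $\bar\lambda=\lambda^{-1}$. Embed $F$ in $\mathbb C$ with $|\lambda|=1$. The equation becomes $\sum|c_i|^2=0$, so all $c_i$ vanish. ∎

Take tensor powers over $F$. Let
$$U_j=1+V+V^{\otimes2}+\dots+V^{\otimes j}$$
be the group of elements with constant term 1 in the tensor algebra truncated above degree $j$. Let $t$ act diagonally. The $i$-th derived subgroup of $U_j$ is trivial in positive degrees below $2^i$. Hence $(U_j\rtimes\mathbb Z)^{(n+1)}=1$ for $j\le k$.

**Lemma 5.** *The natural homomorphism $\pi\to V\rtimes\mathbb Z=U_1\rtimes\mathbb Z$ lifts to $\rho:\pi\to U_k\rtimes\mathbb Z$.*

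*Proof.* The lifts of the $L_i,D_i$ span a free submodule $\Phi\subset H_2(W;\Lambda)$ on which the intersection form is nonsingular. So $H_2(W;\Lambda)=\Phi\oplus\Phi^\perp$. By the Wang sequence, $H_2(W;\Lambda)/(t-1)$ injects into $H_2(W)$, and $\Phi$ already maps onto $H_2(W)$. Hence $\Phi^\perp=(t-1)\Phi^\perp$, and $\Phi^\perp$ is killed by some $q$ with $q(1)=1$.

Let $2\le j\le k$. The only eigenvalue of $t$ on $V^{\otimes j}$ is $\lambda^j$. By (1), every $q$ with $q(1)=1$ acts invertibly on $V^{\otimes j}$. The universal coefficient theorem over $\mathbb Q[t^{\pm1}]$ therefore gives
$$H^2(W;V^{\otimes j})\cong\operatorname{Hom}_\Lambda(\Phi,V^{\otimes j}).$$
So a class in this group is determined by its restrictions to the surfaces $L_i,D_i$.

Suppose we have a lift to $U_{j-1}\rtimes\mathbb Z$. The obstruction to lifting one step further lies in $H^2(\pi;V^{\otimes j})$, which injects into $H^2(W;V^{\otimes j})$. The given lift kills $\pi^{(n+1)}$, so it is trivial on the fundamental group of each surface. The obstruction thus restricts to zero on each surface, and so it vanishes. ∎

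Both $t$ and $t^{-1}$ satisfy the monic integral polynomial $p^r$ on $V$. So $V$ contains a finitely generated subgroup $V_0$, invariant under $t^{\pm1}$, that spans it over $\mathbb Q$. Let $V_0^i\subset V^{\otimes i}$ be the subgroup generated by products of $i$ elements of $V_0$, and put
$$U=1+V_0+\dots+V_0^k,\qquad Z=1+V_0^k,\qquad\Gamma=U\rtimes\langle t\rangle.$$
Since $\pi$ is finitely generated, we can divide $V_0$ by a suitable integer to arrange that $\rho(\pi)\subset\Gamma$.

The groups $U$ and $U/Z$ are finitely generated, torsion-free and nilpotent, and $Z$ is central in $U$. The group $\Gamma$ is polycyclic and PTFA, with
$$\Gamma^{(n)}\subset Z,\qquad \Gamma^{(n+1)}=1.$$
Recall that rational group rings of polycyclic groups are Noetherian.

By Lemma 2(b), $\rho$ induces a homomorphism on $\pi_1M_0$. It maps each $\pi_1E_j$ into the abelian group $Z$, so it factors through $d_*$. We write $\rho$ for all these homomorphisms. Put
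$$g_j=\rho(\gamma_j)=1+w_j\in Z.$$
This is also the image of the meridian of the knot with exterior $E_j$.

**Lemma 6.** *For $j$ belonging to the copies of $K_{\ell_0}$, the vectors $w_j$ are pairwise $F$-linearly independent, and $tw_j=\lambda^kw_j$. In particular, $g_1,g_2$ generate $\mathbb Z^2$, and $g_3=g_1g_2$.*

*Proof.* Let $x_{i,r}$ be the term of degree $2^r$ in $\rho(a_{i,r})$. The terms of lower positive degree vanish, and
$$x_{i,r+1}=x_{i+1,r}\otimes x_{i+2,r}-x_{i+2,r}\otimes x_{i+1,r}.$$
By Lemma 4 and induction on $r$, these vectors, taken over all copies of $K_{\ell_0}$, are independent eigenvectors with eigenvalue $\lambda^{2^r}$. In each copy, the three vectors $w_j$ are $x_{1,n-1}$, $x_{2,n-1}$ and their sum. ∎

## 5. Injective modules with an invariant trilinear form

**Proposition 7.** *For any $\beta_1,\beta_2,\beta_3\in\mathbb Q^\times$ there are injective $\mathbb Q\Gamma$-modules $I_1,I_2,I_3$, elements $v_i\in I_i$, and a $\Gamma$-invariant trilinear form $\tau:I_1\times I_2\times I_3\to\mathbb Q$ such that*
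$$g_iv_i=\beta_iv_i,\qquad\tau(v_1,v_2,v_3)=1,\qquad\tau(v_1,v_2,\gamma v_3)=0\ \text{ for }\gamma\in\Gamma\setminus U.$$

We build the modules by repeated Novikov completion. Let $G_0$ be a normal subgroup of a polycyclic group $G$, and let $I$ be an injective $\mathbb QG_0$-module. The coinduced module
$$\widehat I=\{f:G\to I\mid f(hx)=hf(x)\text{ for }h\in G_0\},\qquad(\gamma f)(x)=f(x\gamma),$$
is injective over $\mathbb QG$. If $G/G_0$ is infinite cyclic, generated by the image of $s$, define the submodules
$$I^\pm=\{f\in\widehat I\mid f(s^i)=0\text{ for }\pm i\gg0\}.$$

**Lemma 8.** *The modules $I^\pm$ are injective over $\mathbb QG$.*

*Proof.* By symmetry it suffices to treat $I^+$. Evaluation at 1 identifies $\operatorname{Hom}_G(Y,I^+)$ with the set of $G_0$-maps $\psi:Y\to I$ satisfying
$$\text{for each }y\in Y,\quad\psi(s^iy)=0\text{ for }i\gg0.\tag{2}$$
By Baer's criterion, it suffices to extend such a $\psi$ from a left ideal $Y$ to $\mathbb QG$.

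The skew polynomial ring $T=\bigoplus_{i\ge0}\mathbb QG_0\,s^i$ is Noetherian, so $Y\cap T$ is a finitely generated $T$-module. Apply (2) to its generators. For large $e$, we find that $\psi$ vanishes on
$$s^e(Y\cap T)=Y\cap s^eT.$$
Since $I$ is injective, $\psi$ extends from $Y/(Y\cap s^eT)$ to a $G_0$-map $\mathbb QG/s^eT\to I$. This extension satisfies (2). ∎

*Proof of Proposition 7.* Start with $A=\langle g_1,g_2\rangle$. Define homomorphisms $\varphi_i:A\to\mathbb Z$ by
$$(\varphi_1,\varphi_2,\varphi_3)(g_1^xg_2^y)=(y,\,-x,\,x-y).$$
Then $\ker\varphi_i=\langle g_i\rangle$ and $\varphi_1+\varphi_2+\varphi_3=0$.

Let $I_i$ consist of the functions $A\to\mathbb Q$ on whose support $\varphi_i$ is bounded below. This is an injective $\mathbb QA$-module, by Lemma 8 applied to the injective module of all functions on $\langle g_i\rangle$. A subset of $A$ on which all three $\varphi_i$ are bounded below is finite. So
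$$\tau(f_1,f_2,f_3)=\sum_{x\in A}f_1(x)f_2(x)f_3(x)$$
is a well-defined invariant form. Let $v_i(g_i^e)=\beta_i^e$, and let $v_i$ vanish off $\langle g_i\rangle$. Then $g_iv_i=\beta_iv_i$ and $\tau(v_1,v_2,v_3)=1$.

Now choose a subnormal series from $A$ to $\Gamma$ with cyclic quotients, whose last step is $U\lhd\Gamma$. At a step $G_0\lhd G$, replace $(I_1,I_2,I_3)$ by

- $(\widehat I_1,\widehat I_2,\widehat I_3)$ if the quotient is finite;
- $(I_1^+,I_2^-,\widehat I_3)$ if it is infinite.

The new modules are injective. Replace $\tau$ by
$$\sum_{x\in G_0\backslash G}\tau\big(f_1(x),f_2(x),f_3(x)\big).$$
This sum is finite and $G$-invariant. Replace $v_i$ by the function supported on $G_0$ with value $v_i$ at 1.

The first two required identities persist at every step. After the last step, $v_1$ is supported on $U$, while $\gamma v_3$ is supported on another coset if $\gamma\notin U$. This gives the third identity. ∎

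## 6. Proof of Theorem A

Using Lemma 2(b), put
$$\mathcal A=H_1(M;\mathbb Q\Gamma)=H_1(M_0;\mathbb Q\Gamma),\qquad P=\ker\big(\mathcal A\to H_1(W;\mathbb Q\Gamma)\big).$$

### 6.1 The structure of $\mathcal A$

Suppose $E_j$ is the exterior of $\pm J_\ell$. Its rational Alexander module, over $\mathbb Q[s^{\pm1}]$, is the sum of two one-dimensional modules $\mathbb Q_\beta$, where $s$ acts by $\beta=\alpha_\ell^{\pm1}$. Let $\eta_{j,\beta}$ denote the two components of $\eta_j$, and also their images in $\mathcal A$. Then $(g_j-\beta)\eta_{j,\beta}=0$. Put
$$N_{j,\beta}=\mathbb Q\Gamma/\mathbb Q\Gamma(g_j-\beta).$$
This module is zero if $g_j=1$.

Since $\beta\neq1$, we have $H^*(\partial E_j;\mathbb Q_\beta)=0$ and
$$H^1(E_j,\partial E_j;\mathbb Q_\beta)\cong H^1(E_j;\mathbb Q_\beta)\cong\operatorname{Hom}\big(H_1(E_j;\mathbb Q[s^{\pm1}]),\mathbb Q_\beta\big).$$
Take the class sending $\eta_{j,\beta}$ to 1. Change coefficients along $\mathbb Q_\beta\to N_{j,\beta}$, and extend by zero outside $E_j$. This gives a class in $H^1(M_0;N_{j,\beta})$ supported in $E_j$. Evaluating it defines a homomorphism
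$$\mathrm{pr}_{j,\beta}:\mathcal A\to N_{j,\beta}.$$
It sends $\eta_{j,\beta}$ to 1 and every other $\eta_{j',\beta'}$ to 0. Hence
$$\mathcal A=\mathcal A_0\oplus\bigoplus_{j,\beta}N_{j,\beta},$$
where $\mathcal A_0$ is the common kernel of the projections.

By excision in the mapping cylinder of $d$, the kernel of $d_*:\mathcal A\to H_1(M_1;\mathbb Q\Gamma)$ is generated by the images of the kernels of
$$H_1(E_j;\mathbb Q\Gamma)\to H_1(S^1\times D^2;\mathbb Q\Gamma).$$
So it is generated by the $\eta_{j,\beta}$, and $\mathcal A_0$ embeds in $H_1(M_1;\mathbb Q\Gamma)$. As $M_1$ is fibered, its $\Gamma$-cover is homotopy equivalent to a $U$-cover of a closed surface. Therefore *$\mathcal A_0$ is a Noetherian $\mathbb QU$-module*.

### 6.2 Projections that vanish on $P$

**Lemma 9.** *For each $j\in\{1,2,3\}$ there is $\beta_j\in\{\alpha_{\ell_0}^{\pm1}\}$ with $\mathrm{pr}_{j,\beta_j}(P)=0$.*

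*Proof.* Write $g=g_j$ and $\alpha=\alpha_{\ell_0}$. For $\beta=\alpha^{\pm1}$, put $O_\beta=\mathbb QU/(g-\beta)$. Then
$$N_{j,\beta}=\bigoplus_{i\in\mathbb Z}t^iO_\beta.$$

*Step 1: $O_\beta$ is a domain.* Write $g=c^e$, with $c$ primitive in the free abelian group $Z$ and $e\geq 1$. The polynomial $c^e-\beta$ is irreducible, by Eisenstein's criterion at $\ell_0$ applied to it or its reciprocal. So $O_\beta$ is a crossed product of the field $\mathbb Q[c]/(c^e-\beta)$ with $U/\langle c\rangle$. That group is torsion-free nilpotent, hence orderable. Comparing leading terms shows that $O_\beta$ is a domain.

*Step 2: if $(j',\beta')\ne(j,\beta)$ and $g'$ is a conjugate of $g_{j'}$, then $g'-\beta'\ne0$ in $O_\beta$.* Coset representatives of $\langle g\rangle$ form a $\mathbb Q$-basis of $O_\beta$. So vanishing would mean that $g'=g^b$ and $\beta'=\beta^b$ for some integer $b$.

Both $\beta$ and $\beta'$ are ratios of consecutive integers. It follows that $b=\pm1$ and that $j'$ belongs to a copy of $K_{\ell_0}$. Lemma 6 then gives $\lambda^{ki}w_{j'}=b\,w_j$ for some $i$, and hence $j'=j$. Thus $\beta'\neq\beta$, so $b=-1$ and $\lambda^{ki}=-1$. This is impossible, since $\lambda$ is not a root of unity.

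*Step 3: if $\mathrm{pr}_{j,\beta}(P)\ne0$, then $P\cap N_{j,\beta}\ne0$.* Let $\Sigma$ be the multiplicative set generated by the elements $g'-\beta'$ of Step 2. These elements commute, and their set is invariant under conjugation. Each element of each other summand $N_{j',\beta'}$ is killed by an element of $\Sigma$. By Steps 1 and 2, $\Sigma$ acts injectively on $N_{j,\beta}$. Hence
$$P'=P\cap(\mathcal A_0\oplus N_{j,\beta})$$
has nonzero projection to $N_{j,\beta}$.

Suppose $P\cap N_{j,\beta}=0$. Then $P'$ embeds in $\mathcal A_0$, so it is finitely generated over $\mathbb QU$. Its projection therefore lies in finitely many of the summands $t^iO_\beta$. A nonzero $t$-invariant subspace cannot do so.

*Step 4: conclusion.* Suppose the lemma fails. By Step 3, $P$ contains nonzero elements $r\eta_{j,\alpha}$ and $r'\eta_{j,1/\alpha}$. Here
$$r\notin\mathbb Q\Gamma(g-\alpha),\qquad\overline{r'}\notin(g-\alpha)\mathbb Q\Gamma.$$
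The pairing of $\eta_{j,\alpha}$ with $\eta_{j,1/\alpha}$ can be computed by chains in $E_j$. The classical Blanchfield form of $J_{\ell_0}$ is nonsingular and vanishes on each eigenline. So this pairing is $\kappa(g-\alpha)^{-1}$ with $\kappa\in\mathbb Q^\times$. Lemma 1 now gives
$$r\,(g-\alpha)^{-1}\,\overline{r'}\in\mathbb Q\Gamma.\tag{3}$$

Write $r=\sum t^ir_i$ and $\overline{r'}=\sum r'_it^i$, with $r_i,r_i'\in\mathbb QU$. Discard the terms whose coefficients are divisible by $g-\alpha$. This does not affect (3), and both sums remain nonempty. Let $i$ and $i'$ be their top degrees. The term of top degree in (3) is
$$t^i\,r_ir'_{i'}(g-\alpha)^{-1}\,t^{i'}.$$
Hence $g-\alpha$ divides $r_ir'_{i'}$, contradicting Step 1. ∎

### 6.3 The triple cup product

Apply Proposition 7 with the $\beta_i$ of Lemma 9. For $i=1,2,3$, define
$$x_i:\mathcal A\xrightarrow{\ \mathrm{pr}_{i,\beta_i}\ }N_{i,\beta_i}\xrightarrow{\ 1\mapsto v_i\ }I_i.$$
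Then $x_i(\eta_i)=v_i$, and $x_i(\eta_j)=0$ for all $j\ne i$.

Since $I_i$ is injective, every space $Y$ over $\Gamma$ satisfies
$$H^1(Y;I_i)=\operatorname{Hom}_\Gamma(H_1(Y;\mathbb Q\Gamma),I_i).$$
So we may regard $x_i$ as a cohomology class. It vanishes on $P$, so by injectivity it extends over $W$. As $[M]$ is zero in $H_3(W;\mathbb Q)$, we get
$$\langle\tau_*(x_1\cup x_2\cup x_3),[M]\rangle=0.\tag{4}$$

We now compute the same number from the claspers. Let $X\supset M_0\cup M$ be the space of Lemma 2. The $x_i$ are classes on $X$. By (Y), the difference $[M]-[M_0]\in H_3(X)$ is a sum of 3-tori, one for each clasper.

On $M_0$, the classes $x_i$ are supported in the disjoint sets $E_i$. So their product vanishes there.

On each 3-torus the coefficient systems are trivial. If its leaves have classes $e_1,e_2,e_3\in\mathcal A$, it contributes
$$\pm\sum_{\sigma\in S_3}\operatorname{sgn}(\sigma)\,\tau\big(x_1(e_{\sigma(1)}),x_2(e_{\sigma(2)}),x_3(e_{\sigma(3)})\big).$$
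Outside the distinguished copy, the $x_i$ vanish on all leaves, so the contribution is zero. In the distinguished copy, Proposition 3 gives
$$e_1=\eta_1,\qquad e_2=\eta_2,\qquad e_3=\pm(\rho(\mu)-1)\eta_3.$$
Since $\rho(\mu)\notin U$, the total is
$$\pm\tau\big(v_1,v_2,(\rho(\mu)-1)v_3\big)=\mp1.$$
This contradicts (4), and Theorem A follows. ∎

## 7. Proof of Theorem B

Notation from Sections 3–6 is not used here. Let
$$S=\{q\in\Lambda: q(1)=\pm1\},\qquad E=S^{-1}\Lambda/\Lambda\subset\mathbb Q(t)/\Lambda.$$
By Gauss's lemma, $E$ is torsion-free as an abelian group. For a $\Lambda$-module $Y$, write $Y_t=Y/(t-1)Y$.

### 7.1 A vanishing lemma

**Lemma 10.** *For $j=1,2,3$ we have $(E^{\otimes j})_t=0$. Here tensor products are over $\mathbb Z$, and $t$ acts diagonally.*

*Proof.* The element $t-1$ acts invertibly on any $S$-torsion module, which gives the case $j=1$. For $j=2$, the group is $E\otimes_\Lambda\overline E$. It vanishes because the first factor is $S$-divisible and the second is $S$-torsion.

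For $j=3$, let $R=\mathbb Z[x^{\pm1},y^{\pm1},z^{\pm1}]/(xyz-1)$. For $q\in S$, let $\mathfrak a_q$ be the ideal $(q(x),q(y),q(z))$. Since $E=\varinjlim\Lambda[1/q]/\Lambda$, the Čech description of local cohomology gives
$$(E^{\otimes3})_t=\varinjlim_{q\in S}H^3_{\mathfrak a_q}(R),$$
where $S$ is directed by divisibility.

We show that this module vanishes at each maximal ideal $\mathfrak m$. The ring $R_{\mathfrak m}$ is regular of dimension 3, and its residue field $\mathbb F$ is finite. We use the Hartshorne–Lichtenbaum theorem [Har, Thm. 3.1] in the following form: for a regular local ring $R'$ of dimension 3 and an ideal $\mathfrak a$ with $\dim R'/\mathfrak a>0$, one has $H^3_{\mathfrak a}(R')=0$.

If one of $x,y,z$ equals 1 in $\mathbb F$, then every $\mathfrak a_qR_{\mathfrak m}$ is the unit ideal, and we are done. Otherwise, it suffices to find a prime $\mathfrak p\subsetneq\mathfrak m$ and an element $q\in S$ with $\mathfrak a_q\subset\mathfrak p$. The theorem then applies to all multiples of $q$.

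Let $u_0,v_0,w_0\in\mathbb F$ be the residues of $1/(1-x)$, $1/(1-y)$ and $1/(1-z)$. None of them is 0 or 1. They satisfy $(u-1)(v-1)(w-1)=uvw$, which can be rewritten as
$$(u+v-1)(u+w-1)=u(u-1).\tag{5}$$
In particular, $u_0+v_0-1\ne0$.

Let $\mathcal O=\mathbb Z[\zeta]$, where $\zeta$ is a primitive $(|\mathbb F|-1)$-th root of unity. There is a surjection $\mathcal O\to\mathbb F$ sending $\zeta$ to a generator of $\mathbb F^\times$. Lift $u_0$ to any $u\in\mathcal O$, and lift $u_0+v_0-1$ to a root of unity $\epsilon$. Put
$$v=\epsilon+1-u,\qquad w=\epsilon^{-1}u(u-1)+1-u.$$
Then $(u,v,w)$ is a solution of (5) in algebraic integers, and it lifts $(u_0,v_0,w_0)$.

Send $x,y,z$ to $1-1/u$, $1-1/v$, $1-1/w$. This defines a map from $R$ to the localization of $\mathcal O$ at $\ker(\mathcal O\to\mathbb F)$, lifting $R\to\mathbb F$. Its kernel $\mathfrak p$ is a prime contained in $\mathfrak m$. It differs from $\mathfrak m$ because $R/\mathfrak p$ has characteristic zero.

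Finally, choose a monic $f\in\mathbb Z[X]$ having $u,v,w$ as roots, and put
$$q(t)=(1-t)^{\deg f}f\big(1/(1-t)\big).$$
Then $q(1)=1$ and $\mathfrak a_q\subset\mathfrak p$. ∎

**Corollary 11.** *Let $D=E^r$. The map $\Omega_3^{\rm spin}(B(D\rtimes\mathbb Z))\to\Omega_2^{\rm spin}(BD)$, given by taking the transverse preimage of a point of $B\mathbb Z=S^1$, is injective.*

*Proof.* By the Wang sequence, the kernel is $\Omega_3^{\rm spin}(BD)_t$. The group $D$ is a directed union of free abelian groups, and tori split stably into spheres. So the Atiyah–Hirzebruch spectral sequence of $BD$ collapses.

Thus $\Omega_3^{\rm spin}(BD)$ has a $t$-invariant filtration with quotients $D/2$, $(\bigwedge^2D)/2$ and $\bigwedge^3D$. Each is a quotient of some $D^{\otimes j}$ with $1\le j\le3$, so each has zero coinvariants by Lemma 10. The result follows because taking coinvariants is right exact. ∎

### 7.2 A null-bordism

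Let $K$ be algebraically slice. Put $M=M_K$ and $A=H_1(M;\Lambda)$. The classical Blanchfield form on $A$ takes values in $E$.

Choose a Seifert surface with a geometric symplectic basis $a_i,b_i$ such that the Seifert form vanishes on the span of the $a_i$. We recall why the lifts of the $a_i$ lie in a submodule $P=P^\perp$ of $A$ (compare [Ke]).

Let $\Theta$ be the Seifert matrix. On the linking duals of the basis, $A$ is presented by $t\Theta-\Theta^T$, and the Blanchfield form has matrix $(1-t)(\Theta-t\Theta^T)^{-1}$. By the block form of $\Theta$, the duals of the $b_i$ generate an isotropic submodule that contains the lifts of the $a_i$. The quotient by this submodule is presented by an off-diagonal block, so it has half the rational dimension of $A$. Let $P$ be the preimage in $A$ of the rational span of this submodule. Since the rational form is nonsingular and $E$ is $\mathbb Z$-torsion-free, $P=P^\perp$.

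Choose generators $y_1,\dots,y_r$ of $P$, and define
$$\xi=(\xi_1,\dots,\xi_r):A\to D=E^r,\qquad \xi_i(x)=\mathrm{Bl}(x,y_i).$$
Its kernel is $P$. It induces a homomorphism $\pi_1M\to A\rtimes\mathbb Z\to D\rtimes\mathbb Z$.

Give $M$ the spin structure that agrees with that of $S^3$ on the knot exterior. The map of Corollary 11 sends $[M]$ to the class of the capped Seifert surface. The curves $a_i$ map to zero in $D$. The spin quadratic form, which is self-linking modulo 2, also vanishes on them. So this surface bounds a spin handlebody over $BD$.

By Corollary 11, $M$ bounds a compact connected smooth spin 4-manifold $W$ over $D\rtimes\mathbb Z$. The kernel of $H_1(W;\Lambda)\to D$ is finitely generated. Kill it by spin surgeries on circles. Then
$$B:=H_1(W;\Lambda)\subset D,\qquad\ker(A\to B)=P.$$
Since $t-1$ is invertible on $B$, the map $H_1(M)\to H_1(W)$ is an isomorphism.

We do not claim that $A\to B$ is onto. This is why the obstruction of [PP] does not apply.

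### 7.3 The intersection form

**Lemma 12.** *The adjoint of the intersection form,*
$$H_2(W;\Lambda)\to H_2(W;\Lambda)^*=\overline{\operatorname{Hom}_\Lambda(H_2(W;\Lambda),\Lambda)},$$
*is onto.*

*Proof.* The module $B$ embeds in $(\Lambda/q)^r$ for some $q\in S$. The latter has projective dimension at most 1, and $\Lambda$ has global dimension 2. So $\operatorname{Ext}^2_\Lambda(B,\Lambda)=0$. By the universal coefficient spectral sequence, every functional on $H_2(W;\Lambda)$ is therefore given by a class
$$c\in H^2(W;\Lambda)\cong H_2(W,M;\Lambda).$$
Its boundary $\partial c$ lies in $P$.

Regard $\xi_i$ as a class in $H^1(M;\mathbb Q(t)/\Lambda)$. By the definition of the Blanchfield form, its Bockstein is Poincaré dual to $\pm y_i$. By construction, $\xi_i$ extends over $W$. The Bockstein of the extension is dual to a torsion class in $H_2(W,M;\Lambda)$ with boundary $\pm y_i$.

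Subtract a combination of these torsion classes from $c$ to make $\partial c=0$. This does not change the functional, and now $c$ comes from $H_2(W;\Lambda)$. ∎

The dual of a finitely generated $\Lambda$-module is projective, because $\Lambda$ has global dimension 2. It is therefore free [Sw]. By Lemma 12 and a comparison of ranks,
$$H_2(W;\Lambda)=\Phi\oplus(\text{torsion}),$$
where $\Phi$ is free and carries a nonsingular hermitian form.

The Wang sequence gives $H_2(W)=H_2(W;\Lambda)_t$. This group is torsion-free, since $H_1(W,M)=0$. Its rank and the rank of $\Phi$ both equal $\chi(W)$. Hence $H_2(W)=\Phi_t$.

Attach a 2-handle along a meridian so that the boundary becomes $S^3$, and then add a 4-ball. The result is a closed smooth 4-manifold with $H_1=0$ and the same even intersection form as $W$. By Rochlin's theorem, its signature is divisible by 16. After taking connected sums with copies of $\pm K3$, we may assume that $W$ has signature zero.

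Each self-intersection in $\Phi$ is a symmetric Laurent polynomial with even value at 1. So the form has a quadratic refinement and defines a class in $L_4(\mathbb Z[\mathbb Z])$. This group is infinite cyclic and is detected by the signature [Sh]. Hence the form is stably hyperbolic. After adding copies of $S^2\times S^2$, we may assume that $\Phi$ has a hyperbolic basis.

Represent this basis by connected immersed surfaces that lift to the infinite cyclic cover. Add local kinks so that their normal Euler numbers vanish. Apart from one point for each hyperbolic pair, all intersections and self-intersections then occur in pairs with opposite signs and the same element of $\mathbb Z$. Remove each pair by tubing one sheet along an arc in the other. The surfaces still lift, and they represent the same classes.

We obtain embedded surfaces $L_i,D_i$ with trivial normal bundles and the required intersections. They form a basis of $H_2(W)$. Their fundamental groups map into $\ker(\pi_1W\to\mathbb Z)=\pi_1(W)^{(1)}$. So $W$ is a 1-solution, and Theorem B follows. ∎
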